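# Exponential-algebraic closedness modulo an arbitrary infinite group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let 𝓗 be any infinite subgroup of ℂ\*. We prove that every rotund subvariety of ℂⁿ × (ℂ\*)ⁿ has a Zariski dense set of points with $y_ie^{-x_i}\in\mathscr H$ for all $i$. Kirby proved this for 𝓗 dense in ℂ\*. For finite 𝓗, the statement for free rotund varieties is Zilber's exponential-algebraic closedness conjecture. We deduce that complex exponentiation blurred by any nontrivial countable divisible group is quasiminimal. This answers Kirby's question about exp(ℚ) and the roots of unity.

## 1. Introduction

Write $T=\mathbb C^*$ and $G^n=\mathbb C^n\times T^n$. An integer matrix $M$ with $n$ columns acts by $M\cdot(x,y)=(Mx,y^M)$. An irreducible subvariety $V\subseteq G^n$ is *rotund* if $\dim M\cdot V\ge\operatorname{rk}M$ for every $M$. It is *free* if neither $m\cdot x$ nor $y^m$ is constant on $V$ for any nonzero $m\in\mathbb Z^n$.

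Following [Ki], a structure is *quasiminimal* if every subset invariant under the automorphisms fixing some countable set pointwise is countable or co-countable.

Zilber conjectured that $\mathbb C_{\exp}=\langle\mathbb C;+,\cdot,\exp\rangle$ is quasiminimal. His *exponential-algebraic closedness* conjecture (EAC) says that every free rotund variety meets the graph of exp [Z]. Bays and Kirby proved that EAC implies quasiminimality [BK]. Both conjectures are open; see [As, De] for recent accounts.

For a subgroup $\mathscr H\le T$, Kirby defined the *blurred exponential*
$$\Gamma_{\mathscr H}=\{(x,y)\in \mathbb C\times T: ye^{-x}\in\mathscr H\},\qquad \mathbb C_{\mathscr H}=\langle\mathbb C;+,\cdot,\Gamma_{\mathscr H}\rangle .$$

### Previous results

The best previous result I know for arbitrary rotund varieties is Kirby's: they all meet $\Gamma_{\mathscr H}^n$ if 𝓗 is **dense** in $T$ [Ki, Proposition 6.2]. He deduced that $\mathbb C_{\mathscr H}$ is quasiminimal for countable dense divisible 𝓗, such as $\exp(\mathbb Q+2\pi i\mathbb Q)$ [Ki, Theorem 7.2]. (Divisibility is implicit there, as part of the definition of a Γ-field.) In [Ki, §8] he asked whether the same holds for $\exp(\mathbb Q)$ or $\exp(2\pi i\mathbb Q)$, where his argument breaks down.

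EAC itself is known for special classes of varieties, including:

- those projecting dominantly to $\mathbb C^n$ (Brownawell–Masser [BM]; see also [DFT, AKM]);
- those projecting to a curve in $\mathbb C^n$ (Mantova–Masser [MM]);
- products of a linear space with a subvariety of $T^n$ (Gallinaro [Ga]).

Gallinaro and Kirby used the last case to prove that the complex field with all power functions is quasiminimal [GK]. Aslanyan recently proved the analogue of EAC for the $j$-function [As].

### New results

**Theorem A.** *Let $\mathscr H\le T$ be any infinite subgroup. For every rotund $V\subseteq G^n$, the set $V\cap\Gamma_{\mathscr H}^n$ is Zariski dense in $V$.*

The group may be discrete. For example, every rotund variety has a point with $y_i=2^{k_i}e^{x_i}$ for some integers $k_i$.

**Theorem B.** *Let $\mathscr H\le T$ be countable.*

1. *If 𝓗 contains a nontrivial divisible subgroup, then $\mathbb C_{\mathscr H}$ is quasiminimal. This applies to $\exp(\mathbb Q)$, to the roots of unity, and to the $p$-power roots of unity for a single prime $p$.*
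2. *Otherwise, $\mathbb C_{\mathscr H}$ is quasiminimal if and only if $\mathbb C_{\exp}$ is.*

**Theorem C.** *Let $V\subseteq G^n$ be rotund.*

1. *The map $(x,y)\mapsto(\operatorname{Re}x_i-\log|y_i|)_i$ sends every nonempty Zariski open subset of $V$ onto $\mathbb R^n$.*
2. *For every sufficiently large integer $k$, the variety $[k]V=\{(kx,y^k):(x,y)\in V\}$ meets the graph of the unblurred exponential.*

For the products treated in [Ga], solving $\operatorname{Re}x=\log|y|$ is a step in Gallinaro's proof.

I do not prove EAC or the quasiminimality of $\mathbb C_{\exp}$. However, the groups not covered above are exactly those for which the problem is one of these conjectures. For quasiminimality this is Theorem B(2).

For Theorem A, let 𝓗 be the group of $k$-th roots of unity. Then $V$ meets $\Gamma_{\mathscr H}^n$ exactly when $[k]V$ meets the graph of exp. Freeness and rotundity pass to images and to components of preimages under $[k]$. So the assertion that $\Gamma^n_{\mathscr H}$ meets all free rotund varieties is equivalent to EAC. Without freeness it is false: the rotund surface $x_1=x_2,\ y_1^k-y_2^k=1$ misses $\Gamma^2_{\mathscr H}$.

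### Methods

There are two independent arguments.

If $\mathscr H\not\subseteq S^1$, we find a boundary divisor on which the system restricts to a rotund system with one equation fewer (§3). This combines Ax's theorem with the Wong sequence of a matrix pencil [W].

If $\mathscr H\subseteq S^1$, we prove a Lefschetz-type vanishing theorem for the real linear combinations of the functions $\operatorname{Re}x_i-\log|y_i|$. We then assemble these over the sphere of coefficients (§4). This uses Brylinski's Radon transform [Br] and microlocal Morse theory [KS], and is in the spirit of generic vanishing theorems on tori [GL].

## 2. Nondegenerate systems

We use the following form of [Ax, Theorem 3].

**Ax's theorem.** *Let Δ be a set of derivations of a field of characteristic zero, with common field of constants $C$. Suppose $\partial z_i=\partial y_i/y_i$ for all $\partial\in\Delta$ and $i=1,\dots,n$. Then*
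$$\operatorname{trdeg}_C C(z,y)\ \ge\ \operatorname{ldim}_{\mathbb Q}(z/C)+\operatorname{rank}(\partial z_i)_{\partial,i}.$$

Here $\operatorname{ldim}_{\mathbb Q}(z/C)$ is the dimension of the ℚ-span of the $z_i$ modulo $C$.

Let $F$ be a finitely generated extension of ℂ, and let $x\in F^n$ and $y\in(F^*)^n$. Put
$$\eta(\mu)=\bigwedge_{i=1}^n(\mu\,dx_i-d\log y_i)\in\Omega^n_{F/\mathbb C}.$$
The next lemma is a standard consequence of Ax's theorem.

**Lemma 2.1.** *For $\mu\in\mathbb C^*$, we have $\eta(\mu)\neq0$ if and only if $\operatorname{trdeg}_{\mathbb C}\mathbb C(Mx,y^M)\ge\operatorname{rk}M$ for all integer matrices $M$. In particular, this condition does not depend on μ.*

*Proof.* We may assume $F=\mathbb C(x,y)$ and, after rescaling $x$, that $\mu=1$.

If $\eta(1)\ne0$, the components of $d(Mx)-d\log y^M$ span a space of dimension $\operatorname{rk}M$. This gives the inequality.

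Conversely, suppose the inequalities hold and $\eta(1)=0$. Let $N=\operatorname{trdeg}_{\mathbb C}F$. The space
$$\Delta=\{\partial\in\operatorname{Der}(F/\mathbb C):\partial x_i=\partial y_i/y_i\text{ for all }i\}$$
has dimension $r>N-n$. An element of Δ killing $x$ is zero, so $\operatorname{rank}(\partial x_i)=r$.

Let $C$ be the constants of Δ and $k=\operatorname{ldim}_{\mathbb Q}(x/C)$. The vectors $m\in\mathbb Z^n$ with $m\cdot x\in C$ form a lattice of rank $n-k$, and they satisfy $y^m\in C$. Hence $\operatorname{trdeg}_{\mathbb C}C\ge n-k$. Ax's theorem now gives $N\ge(n-k)+k+r>N$, a contradiction. ∎

Call $(F,x,y)$ a *nondegenerate system of size $n$* if $\operatorname{trdeg}_{\mathbb C}F=n$ and $\eta(1)\ne0$. A *model* of it is a smooth irreducible variety $X$ with function field $F$, on which the $x_i$ and $y_i^{\pm1}$ are regular and $\eta(1)$ vanishes nowhere. On a model, the map
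$$\theta=(y_1e^{-x_1},\dots,y_ne^{-x_n}):X\to T^n$$
is a local biholomorphism.

**Lemma 2.2.** *Every nonempty Zariski open subset of a rotund $V\subseteq G^n$ contains a locally closed subvariety which, with the coordinate functions, is a model of a nondegenerate system of size $n$.*

*Proof.* By Lemma 2.1, the forms $dx_i-d\log y_i$ are independent at some smooth point $p$ of the open set. Take a general $n$-dimensional linear section of $V$ through $p$. It is smooth at $p$, and the forms remain independent on its tangent space. Pass to a Zariski neighbourhood of $p$. ∎

The main work is in the following two propositions, in which $X$ is a model of a nondegenerate system of size $n$.

**Proposition I.** *If $\mathscr H\le T$ is not contained in $S^1$, then $\theta(X)$ meets $\mathscr H^n$.*

**Proposition II.** *The set $\theta(X)$ meets $(S^1)^n$.*

## 3. Groups not contained in the unit circle

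**Lemma 3.1.** *Let $E$ be finitely generated over ℂ. Let $W$ be a smooth projective geometrically irreducible $E$-variety of dimension $e\ge1$. Let $\omega$ be a nonzero $E$-linear combination of forms $d\log g_1\wedge\dots\wedge d\log g_e$ in $\Omega^e_{E(W)/E}$. Then ω has a pole on $W$.*

*Proof.* Base change along an abstract embedding $E\to\mathbb C$, so that $W$ becomes a complex variety. Suppose that ω is holomorphic.

For each nonzero form $\omega_g=d\log g_1\wedge\dots\wedge d\log g_e$ in the combination, the map $g:W\dashrightarrow(\mathbb P^1)^e$ is generically finite. The trace $g_*\omega$ is a square-integrable rational top form on $(\mathbb P^1)^e$. It is therefore holomorphic, and hence zero. So
$$\int_W\omega\wedge\overline{\omega_g}=\int_{(\mathbb P^1)^e}g_*\omega\wedge\overline{d\log t_1\wedge\dots\wedge d\log t_e}=0 .$$
The integrals converge absolutely, as one sees on a log resolution of the divisors of the $g_i$. Taking a linear combination gives $\int_W\omega\wedge\bar\omega=0$, so $\omega=0$, a contradiction. ∎

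**Lemma 3.2 (residue lemma).** *Let $(F,x,y)$ be a nondegenerate system of size $n$ with $x_1,\dots,x_n$ algebraically dependent over ℂ. After applying an element of $\mathrm{GL}_n(\mathbb Z)$, there are a smooth variety $Y$ with function field $F$ and a prime divisor $D\subset Y$ with the following properties.*

1. *At the generic point of $D$, all the $x_i$ are regular, $y_1,\dots,y_{n-1}$ are units, and $y_n$ vanishes.*
2. *The restrictions of $x_1,\dots,x_{n-1},y_1,\dots,y_{n-1}$ to $D$ form a nondegenerate system of size $n-1$.*

*Proof.* Let $\mathcal D=\operatorname{Der}(F/\mathbb C)$, an $n$-dimensional $F$-vector space. Define $A,B:\mathcal D\to F^n$ by
$$A\partial=(\partial x_i)_i,\qquad B\partial=(\partial y_i/y_i)_i .$$
By hypothesis $A-B$ is invertible and $\ker A\ne0$. Thus $B$ is injective on $\ker A$, and $\Lambda=B(\ker A)$ is nonzero.

A subspace of $F^n$ is *defined over* a subfield $E$ if it is spanned by vectors in $E^n$. It is *rational* if it is defined over ℚ. For a rational subspace $K$, let $F_K$ be the relative algebraic closure in $F$ of
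$$\mathbb C\big(x,\ y^m: m\in\mathbb Z^n\cap K^\perp\big).$$
Put $U_K=\operatorname{Der}(F/F_K)=\ker A\cap B^{-1}K$. Then
$$BU_K=\Lambda\cap K,\qquad \operatorname{trdeg}(F/F_K)=\dim(\Lambda\cap K).\tag{1}$$

A *$K$-adapted basis* of $\mathcal D$ consists of a basis of $U_K$, followed by extensions to $F$ of a basis of $\operatorname{Der}(F_K/\mathbb C)$. In such a basis, both $A$ and the induced map $\bar B:\mathcal D\to F^n/K$ have matrices with entries in $F_K$.

**Step 1: the Wong sequence.** Put $L_0=F^n$ and $L_{i+1}=A(B^{-1}L_i)$. This sequence is decreasing, so $A-B$ maps $B^{-1}L_i$ injectively into $L_i$. Since $\dim\mathcal D=n$, we also have $\dim B^{-1}L_i\ge\dim L_i$. So these dimensions are equal, and
$$\dim L_{i+1}=\dim L_i-\dim(L_i\cap\Lambda).$$
Hence there is a last index $j\ge0$ with $L_j\cap\Lambda\ne0$. With $L=L_{j+1}$, we obtain
$$L_j=L\oplus(L_j\cap\Lambda),\qquad A:B^{-1}L\to L\ \text{ is an isomorphism}.\tag{2}$$

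**Step 2: rational hulls.** Let $K_i$ be the smallest rational subspace containing $L_i\cap\Lambda$. The $K_i$ decrease, so the fields $F_{K_i}$ increase. We prove by induction that

- $(a_i)$ $L_i$ is defined over $F_{K_i}$;
- $(b_i)$ $K_i=(L_i\cap K_i)+(\Lambda\cap K_i)$.

Statement $(a_0)$ is trivial.

Assume $(a_i)$. Let $\Delta=\ker A\cap B^{-1}L_i$. Then $B\Delta=L_i\cap\Lambda$; call its dimension $r$. Since $\Delta\subseteq U_{K_i}$, it kills $F_{K_i}$.

Embed $F$ in the field of meromorphic germs at a point of a model, and extend the elements of Δ as meromorphic vector fields. Choose germs $z=\log y$, and let $C\supseteq F_{K_i}$ be the constants of Δ in this larger field.

For a linear form ℓ with coefficients in $F_{K_i}$, we have $\ell(z)\in C$ exactly when ℓ annihilates $L_i\cap\Lambda$. Applying this to rational forms gives
$$\operatorname{ldim}_{\mathbb Q}(z/C)=\dim K_i .$$
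By $(a_i)$ we can also apply it to equations defining $L_i\cap K_i$, which gives
$$\operatorname{trdeg}_CC(z)\le\dim(L_i\cap K_i).$$
By (1), $\operatorname{trdeg}_CC(y)\le\dim(\Lambda\cap K_i)$. So Ax's theorem yields
$$\dim(L_i\cap K_i)+\dim(\Lambda\cap K_i)\ge\dim K_i+r .$$
The two subspaces on the left intersect in $L_i\cap\Lambda$, which has dimension $r$. This proves $(b_i)$.

In particular $K_i\subseteq L_i+\Lambda$. Writing bars for reduction modulo $K_i$, we get
$$L_{i+1}=A\big(B^{-1}(L_i+\Lambda)\big)=A\big(\bar B^{-1}(\bar L_i+\bar B\ker A)\big).$$
Computing in a $K_i$-adapted basis shows that the right side is defined over $F_{K_i}\subseteq F_{K_{i+1}}$. This proves $(a_{i+1})$.

Now set $K=K_j$, $E=F_K$, $U=U_K$ and $e=\dim U$. Since $0\ne L_j\cap\Lambda\subseteq\Lambda\cap K=BU$, we have $e\ge1$. By $(b_j)$ and (2),
$$K\subseteq L+BU.\tag{3}$$

**Step 3: the leading coefficient of $\eta(\mu)$.** Treat μ as an indeterminate. Fix a $K$-adapted basis $\partial_1,\dots,\partial_n$, so that
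$$\eta(\mu)(\partial_1,\dots,\partial_n)=\det(\mu A-B).$$
Let $\kappa:F^n\to K$ be a projection defined over ℚ. Define $P:\mathcal D\to K$ by $P\partial_i=0$ for $i\le e$ and $P\partial_i=\kappa B\partial_i$ for $i>e$. Since $P$ has image in $K$,
$$\frac{\det(\mu A-B+P)}{\det(\mu A-B)}=\det\big(1_K+P(\mu A-B)^{-1}|_K\big).$$

The map $(\mu A-B)^{-1}$ sends $BU$ into $U\subseteq\ker P$. On $L$ it equals
$$\mu^{-1}A^{-1}(1-\mu^{-1}BA^{-1})^{-1},$$
where $A^{-1}$ is the inverse of the isomorphism in (2). By (3), the ratio of determinants therefore lies in $1+\mu^{-1}F[[\mu^{-1}]]$. So the two determinants have the same leading coefficient.

The first $e$ columns of $\mu A-B+P$ are $-B\partial_1,\dots,-B\partial_e$. The remaining columns are $\mu A\partial_i-(1-\kappa)B\partial_i$, and these have entries in $E[\mu]$. Laplace expansion along the first $e$ columns shows that the leading coefficient of $\eta(\mu)$ is
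$$\omega\wedge\omega_0,\qquad \omega=\sum_{|J|=e}c_J\bigwedge_{i\in J}d\log y_i,\quad c_J\in E.$$
Here $\omega_0\in\Omega^{n-e}_{E/\mathbb C}$ is the top form dual to the chosen basis of $\operatorname{Der}(E/\mathbb C)$. In particular, the image of ω in $\Omega^e_{F/E}$ is nonzero.

**Step 4: the divisor.** Let $W$ be a smooth projective $E$-variety with function field $F$. It is geometrically irreducible because $E$ is algebraically closed in $F$. By Lemma 3.1, ω has a pole along a prime divisor of $W$.

Spread $W$ out to a smooth morphism $Y\to S$. Here $S$ is smooth with function field $E$, the $x_i$ are regular on $S$, and $\omega_0$ generates the canonical sheaf of $S$. Let $D\subset Y$ be the closure of the divisor just found. Then $\omega\wedge\omega_0$ has a pole along $D$. By polynomial interpolation, $\eta(\mu)$ has a pole along $D$ for some $\mu\in\mathbb C^*$.

Since the $x_i$ are regular, the vector $(\operatorname{ord}_Dy_i)_i$ must be nonzero. Use $\mathrm{GL}_n(\mathbb Z)$ to make it $(0,\dots,0,\nu)$ with $\nu>0$. This changes $\eta(\mu)$ at most by a sign. If $q$ is a local equation of $D$, then near the generic point of $D$
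$$\eta(\mu)=\eta'(\mu)\wedge\big(-\nu\,dq/q+\text{a regular form}\big),$$
where $\eta'(\mu)$ is the wedge of the first $n-1$ factors and is regular. Since $\eta(\mu)$ has a pole, the pullback of $\eta'(\mu)$ to $D$ is nonzero. By Lemma 2.1, so is the pullback of $\eta'(1)$. ∎

### Proof of Proposition I

We use induction on $n$, the case $n=0$ being trivial.

**Case 1: the $x_i$ are algebraically independent.** Then θ takes the value $(1,\dots,1)$, by the theorem of Brownawell and Masser. We recall the argument, following [BM, AKM].

Choose a nonzero polynomial $g$ such that $x:X\to\mathbb C^n$ is finite étale over $\{g\ne0\}$. Choose $m\in\mathbb Z^n$ at which the top homogeneous part of $g$ is nonzero. For a small fixed $\varepsilon>0$ and all large integers $k$, the function $|g|$ is uniformly bounded away from zero on the ball with centre $2\pi ikm$ and radius $\varepsilon k$.

Let σ be a holomorphic section of $x$ over this ball. Each $y_i^{\pm1}$ is integral over $\mathbb C[x,1/g]$, so $\log|y_i\circ\sigma|=O(\log k)$. By the Borel–Carathéodory inequality, a suitable branch ℓ of $\log(y\circ\sigma)$ is $O(\log k)$ on the closed ball of half the radius. For large $k$, the map $z\mapsto2\pi ikm+\ell(z)$ sends that closed ball into itself. At a fixed point $z$ we have $e^z=y(\sigma(z))$, as required.

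**Case 2: the $x_i$ are algebraically dependent.** Apply Lemma 3.2. The change of coordinates preserves $\mathscr H^n$.

Shrink $Y$ around the generic point of $D$ so that $Y\setminus D$ is an open subset of $X$. We may also assume that $D=\{q=0\}$ is a model of the smaller system, and that $y_1,\dots,y_{n-1}$ and $y_n/q^\nu$ are units on $Y$.

Put $\theta'=(\theta_1,\dots,\theta_{n-1})$. By induction there is $p\in D$ with $\theta'(p)\in\mathscr H^{n-1}$. The functions $(\theta',q)$ are local analytic coordinates on $Y$ at $p$.

On the disc $\{\theta'=\theta'(p)\}$, the function $\theta_n$ has a zero of order ν at $p$. It therefore takes every sufficiently small nonzero value at a point of the disc outside $D$. Since $\mathscr H\not\subseteq S^1$, one of these values lies in 𝓗. ∎

## 4. The unit circle

Sheaves have rational coefficients, and all sheaf functors are derived. For a complex variety $Y$, let ${}^pD^{\le N}(Y)$ consist of the bounded algebraically constructible complexes $Q$ such that
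$$\dim\operatorname{supp}\underline H^q(Q)\le N-q\quad\text{for all }q.$$
Here $\underline H^q$ is the $q$-th cohomology sheaf and $\dim\emptyset=-\infty$. Verdier duality $\mathbb D$ exchanges ${}^pD^{\le0}$ and ${}^pD^{\ge0}$. The complexes in both are the perverse sheaves. We identify real and holomorphic cotangent vectors by taking real parts.

We use four standard facts.

**(F1)** If $f$ is an affine morphism, then $f_!$ preserves ${}^pD^{\ge0}$. If $f$ is smooth of relative dimension $d$, then $f^*[d]$ is perverse t-exact and commutes with $\mathbb D$ [BBD, §§4.1–4.2].

**(F2)** Let $Q$ be perverse on a smooth variety. Its singular support $SS(Q)$ is a closed, $\mathbb C^*$-conic, algebraic subset of the cotangent bundle, contained in the union of the conormal bundles of an algebraic stratification. Suppose $f$ is holomorphic near $p$, with $f(p)=0$, and $df\notin SS(Q)$ on a punctured neighbourhood of $p$. Then $(R\Gamma_{\{\operatorname{Re}f\ge0\}}Q)_p$ is concentrated in degree $0$. This is the perversity of vanishing cycles [KS, §§8.5, 8.6, 10.3].

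**(F3)** Let $Q$ be as in (F2), let $h$ be a smooth real function, and put $Z=\{h\le c\}$. Suppose that $dh\ne0$ and $dh\notin SS(Q)$ along $\{h=c\}$. Then over $\{h=c\}$ we have $SS(R\Gamma_ZQ)\subseteq SS(Q)+\mathbb R_{\ge0}\,dh$ [KS, Proposition 5.4.8].

**(F4)** Let $\mathcal F$ be a bounded complex on a manifold. Let ψ be a smooth function whose sublevel sets on $\operatorname{supp}\mathcal F$ are compact. Suppose $d\psi\in SS(\mathcal F)$ at only finitely many points $p$, and that each $(R\Gamma_{\{\psi\ge\psi(p)\}}\mathcal F)_p$ is finite-dimensional and concentrated in degree $0$. Then the global cohomology of $\mathcal F$ is concentrated in degree $0$. This follows from the Morse inequalities [KS, Proposition 5.4.20].

### A vanishing lemma

**Lemma 4.1.** *Let $b_1,\dots,b_m\in\mathbb R$ be linearly independent over ℚ. On $\mathcal T=\mathbb C\times T^m$ put*
$$h(t,y)=\operatorname{Re}t-\sum_i b_i\log|y_i|.$$
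*If $Q\in{}^pD^{\le N}(\mathcal T)$, then $H^j_c(\{h\le0\},Q)=0$ for all $j>N$.*

*Proof.* By perverse truncation and shifting, we may assume that $Q$ is perverse and $N=0$. Let $\mathcal S=SS(\mathbb DQ)$. Trivialise $T^*\mathcal T=\mathcal T\times\mathbb C^{m+1}$ by the forms $dt,d\log y_1,\dots,d\log y_m$. Then $dh$ is the constant covector $\beta=(1,-b)$.

*Claim.* There are $\varepsilon>0$ and a compact set $\mathcal K\subset\mathcal T$ such that $(p,\xi)\in\mathcal S$ and $|\xi-\beta|\le\varepsilon$ imply $p\in\mathcal K$.

Suppose not. Then the closure of $\mathcal S$ in $(\mathbb P^1)^{m+1}\times\mathbb C^{m+1}$ contains a point $(p_\infty,\beta)$ with $p_\infty\notin\mathcal T$. Choose a germ of algebraic curve $s\mapsto(t(s),y(s),\xi(s))$ which lies in $\mathcal S$ for $s\neq0$ and tends to this point. Since $\mathcal S$ lies in a finite union of conormal bundles,
$$\xi_0\,dt+\sum_i\xi_i\,d\log y_i=0$$
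along the curve. Here ξ is holomorphic and $\xi(0)=\beta$.

If $t$ had a pole at $s=0$, the first term would have a pole of order at least two. The other terms have at most simple poles, so $t$ is holomorphic. Taking residues now gives $\sum_i b_i\operatorname{ord}_0y_i=0$. By linear independence, all these orders vanish. Thus $p_\infty\in\mathcal T$, a contradiction. This proves the claim.

The algebraic set $\operatorname{Crit}=\{p:(p,\beta)\in\mathcal S\}$ is therefore compact. Since $\mathcal T$ is affine, it is finite.

Fix $c\notin h(\operatorname{Crit})$, and put $Z=\{h\le c\}$ and $\mathcal F=R\Gamma_Z\mathbb DQ$. Choose a smooth proper function $\rho:\mathcal T\to[0,\infty)$ which vanishes near $\mathcal K$ and satisfies $|d\rho|\le\varepsilon$. A slowly increasing function of $(|t|^2+\sum_i\log^2|y_i|)^{1/2}$ will do. The function $\psi=\rho-h$ has compact sublevel sets on $Z$.

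Suppose $d\psi\in SS(\mathcal F)$ at $p$. By (F3), $d\rho-(1+\tau)dh\in\mathcal S$ at $p$ for some $\tau\ge0$. Since $\mathcal S$ is $\mathbb C^*$-conic,
$$\big(p,\ \beta-d\rho/(1+\tau)\big)\in\mathcal S .$$
The claim gives $p\in\mathcal K$. Hence ρ vanishes near $p$, so $p\in\operatorname{Crit}$, and $p$ lies in the interior of $Z$. Near $p$ we have $\mathcal F=\mathbb DQ$, and $\psi=-h$ is the real part of a holomorphic function.

By (F2) and (F4), $H^*(\mathcal T,\mathcal F)$ is concentrated in degree $0$. By Verdier duality, so is $H^*_c(Z,Q)$. Finally, $H^*_c(\{h\le0\},Q)$ is the direct limit of the groups $H_c^*(\{h\le c\},Q)$ as $c$ decreases to $0$. ∎

### The Radon transform

The next lemma is a relative form of Brylinski's theorem that the Radon transform is t-exact up to constant sheaves [Br]. We include the usual proof.

**Lemma 4.2.** *Let $Y$ be a variety, $m\ge1$, and $P\in{}^pD^{\le N}(\mathbb C^m\times Y)$. Put $\mathcal A=\mathbb C^m\setminus\{0\}$ and*
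$$\varphi:\mathcal A\times\mathbb C^m\times Y\to\mathcal A\times\mathbb C\times Y,\qquad(b,x,y)\mapsto(b,\,b\cdot x,\,y).$$
*Let $R=\varphi_!\operatorname{pr}^*P$, where pr forgets $b$. Then there is a distinguished triangle $R'\to R\to R''$ in which $R'\in{}^pD^{\le N+m}$ and $R''$ is pulled back from $Y$.*

*Proof.* We may assume $N=0$. Let $p$ and $q$ be the projections of $\mathbb P^m\times\check{\mathbb P}^m\times Y$ to $\mathbb P^m\times Y$ and $\check{\mathbb P}^m\times Y$. Let $I$ be the incidence locus and $J$ its complement. Define
$$\operatorname{Rad}(K)=q_!\big((p^*K)_I\big)[m-1].$$
The map $p|_I$ is smooth of relative dimension $m-1$, and $q$ is proper. So Rad commutes with $\mathbb D$.

For $K\in{}^pD^{\ge0}$, consider the triangle
$$q_!p^*K[m-1]\to\operatorname{Rad}(K)\to q_!\big((p^*K)_J\big)[m].$$
The map $q|_J$ is affine, so the third term lies in ${}^pD^{\ge0}$ by (F1). Hence the first two terms have the same truncation ${}^p\tau_{<0}$. The first term is pulled back from $Y$ by base change. By (F1), so are its perverse truncations.

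Let $\bar P\in{}^pD^{\le0}(\mathbb P^m\times Y)$ be the extension of $P$ by zero. Taking $K=\mathbb D\bar P$ and dualising, we find that ${}^p\tau_{>0}\operatorname{Rad}(\bar P)$ is pulled back from $Y$.

Let $s:\mathcal A\times\mathbb C\times Y\to\check{\mathbb P}^m\times Y$ send $(b,t,y)$ to $(\{b\cdot x=t\},y)$. It is smooth of relative dimension one, and $R=s^*\operatorname{Rad}(\bar P)[1-m]$ by base change. Applying $s^*[1-m]$ to the truncation triangle of $\operatorname{Rad}(\bar P)$ gives the result. ∎

### Half-spaces in a model

Let $X$ be a model of a nondegenerate system of size $n\ge1$. Put
$$u=(\operatorname{Re}x_i-\log|y_i|)_i:X\to\mathbb R^n,\qquad Z_a=\{p\in X:a\cdot u(p)\le0\}.$$

**Lemma 4.3.** *For each $i\ge0$, the set of nonzero $a\in\mathbb R^n$ with $H_c^{2n-i}(Z_a,\mathbb Q)\ne0$ is contained in a countable union of real algebraic sets of dimension at most $i$.*

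*Proof.* Every nonzero $a$ can be written as $a=bM$, where $M$ is an integer $m\times n$ matrix of rank $m$ and the entries of $b\in\mathbb R^m$ are linearly independent over ℚ. Indeed, take for $b$ a basis of the group generated by the entries of $a$. There are countably many $M$, so we may fix one.

Let $\pi=(Mx,y^M):X\to\mathbb C^m\times T^m$. The submersion $\theta^M:X\to T^m$ factors through π. So every fibre of π has dimension at most $n-m$.

Put $P=\pi_!\mathbb Q_X$. The points whose fibre has dimension $r$ form a constructible set of dimension at most $n-r$. At those points, $\underline H^q(P)$ vanishes for $q>2r$. Since $(n-r)+2r\le2n-m$, we have $P\in{}^pD^{\le2n-m}$.

Apply Lemma 4.2 with $Y=T^m$, obtaining $R'\in{}^pD^{\le2n}$. Use a subscript $b$ for restriction to $\{b\}\times\mathbb C\times T^m$. Let $h$ be the function of Lemma 4.1. Its pullback along $(b\cdot Mx,y^M)$ is $a\cdot u$. So base change gives
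$$H^*_c(Z_a,\mathbb Q)=H^*_c(\{h\le0\},R_b).$$

The fibres of $\{h\le0\}\to T^m$ are closed half-planes, whose compactly supported cohomology vanishes. Since $R''_b$ is pulled back from $T^m$, it contributes nothing. Therefore
$$H^*_c(Z_a,\mathbb Q)=H^*_c(\{h\le0\},R'_b).\tag{4}$$

The support $\Sigma_q$ of $\underline H^q(R')$ has dimension at most $2n-q$. Let $\mathcal A_i$ be the set of $b\in\mathcal A$ such that, for some $q$, the fibre of $\Sigma_q$ over $b$ is nonempty and has dimension at least $2n-i-q$. By the fibre dimension theorem, $\mathcal A_i$ is constructible of complex dimension at most $i$.

For $b\notin\mathcal A_i$ we have $R'_b\in{}^pD^{\le2n-i-1}$. Then (4) and Lemma 4.1 give $H_c^{2n-i}(Z_a,\mathbb Q)=0$. The real points of the Zariski closure of $\mathcal A_i$ form a real algebraic set of dimension at most $i$. So does their image under the injective linear map $b\mapsto bM$. ∎

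### Proof of Proposition II

We must show that $u$ has a zero. Put
$$Z=\{(p,a)\in X\times S^{n-1}:a\cdot u(p)\le0\}.$$
If $u$ has no zero, then $Z\to X$ is proper and its fibres are closed hemispheres. These are contractible, so
$$H_c^{2n}(Z,\mathbb Q)\cong H_c^{2n}(X,\mathbb Q)\ne0.$$
It is therefore enough to prove that $H^{2n}_c(Z,\mathbb Q)=0$.

Let $f:Z\to S^{n-1}$ be the projection, and put $\mathcal G_i=R^{2n-i}f_!\mathbb Q$. Its stalk at $a$ is $H_c^{2n-i}(Z_a,\mathbb Q)$. By the Leray spectral sequence, it suffices to show that $H^i(S^{n-1},\mathcal G_i)=0$ for every $i\ge0$.

Let $N_i\subseteq S^{n-1}$ be the set where the stalk of $\mathcal G_i$ is nonzero, and let $a\in N_i$. Since $Z_{\lambda a}=Z_a$ for $\lambda>0$, the ray through $a$ is covered by the countably many algebraic sets of Lemma 4.3. One of them, say Σ, contains infinitely many points of the ray, and hence the line $\mathbb Ra$.

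For each such Σ, the set $\{a\in S^{n-1}:\mathbb Ra\subseteq\Sigma\}$ is compact and semialgebraic of dimension at most $i-1$. Thus $N_0$ is empty. For $i\geq1$, every compact subset of $N_i$ has covering dimension at most $i-1$, by the countable closed sum theorem of dimension theory.

The support of a local section of $\mathcal G_i$ is closed in its domain and contained in $N_i$. Restricting sections to relatively compact open subsets of their domains shows that $\mathcal G_i$ is a filtered union of subsheaves supported on compact subsets of $N_i$. Each of these subsheaves has $H^i=0$, by the dimension bound. Cohomology on a compact Hausdorff space commutes with filtered colimits, so $H^i(S^{n-1},\mathcal G_i)=0$. ∎

## 5. Proofs of the theorems

**Proof of Theorem A.** Given a nonempty Zariski open subset of $V$, choose a model $X$ inside it by Lemma 2.2. We must show that $\theta(X)$ meets $\mathscr H^n$.

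If $\mathscr H\not\subseteq S^1$, this is Proposition I. Otherwise 𝓗 is an infinite subgroup of $S^1$, so it is dense in $S^1$. Since θ is open, Proposition II shows that $\theta(X)\cap(S^1)^n$ is a nonempty open subset of $(S^1)^n$. It therefore meets $\mathscr H^n$. ∎

**Proof of Theorem C.** Choose $X$ as above. For $c\in\mathbb R^n$, it is also a model of the system $(x-c,y)$. Proposition II applied to that system proves (1).

For every sufficiently large $k$, the nonempty open subset $\theta(X)\cap(S^1)^n$ of $(S^1)^n$ contains a tuple of $k$-th roots of unity. At a preimage of this tuple we have $y_i^k=e^{kx_i}$ for all $i$. This proves (2). ∎

For Theorem B we need two published results. A *full Γ-field* is an algebraically closed field $F$ of characteristic zero with a divisible subgroup $\Gamma\le F\times F^*$ that projects onto both factors. It has the *countable closure property* if finite sets have countable closure in its associated pregeometry [Ki, §3.2].

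- If a full Γ-field has the countable closure property, and $\Gamma^n\cap V$ is Zariski dense in every free rotund $V\subseteq G^n$ of dimension $n$, then it is quasiminimal ([BK, Corollary 11.7]; see [Ki, Fact 4.7]).
- If 𝓗 is countable and divisible, then $\mathbb C_{\mathscr H}$ has the countable closure property ([Z, Lemma 5.12] and [Ki, Corollary 3.10]).

**Proof of Theorem B.** Let $\mathscr H_0$ be the maximal divisible subgroup of 𝓗. The map $(x,y)\mapsto(x,ye^{-x})$ is a group isomorphism $\Gamma_{\mathscr H}\to\mathbb C\times\mathscr H$. So $\Gamma_{\mathscr H_0}$ is the maximal divisible subgroup of $\Gamma_{\mathscr H}$, and every automorphism of $\mathbb C_{\mathscr H}$ preserves it.

Conversely, $\Gamma_{\mathscr H}$ is generated by $\Gamma_{\mathscr H_0}$ and $\{0\}\times\mathscr H$. So it is preserved by every automorphism of $\mathbb C_{\mathscr H_0}$ that fixes 𝓗 pointwise. Hence
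$$\operatorname{Aut}(\mathbb C_{\mathscr H}/A)=\operatorname{Aut}(\mathbb C_{\mathscr H_0}/A)\quad\text{for every countable }A\supseteq\mathscr H .$$
Quasiminimality can be tested on such sets $A$ alone, because enlarging the parameter set preserves invariance. Thus $\mathbb C_{\mathscr H}$ is quasiminimal if and only if $\mathbb C_{\mathscr H_0}$ is.

If $\mathscr H_0$ is trivial, then $\mathbb C_{\mathscr H_0}=\mathbb C_{\exp}$, which proves (2). Otherwise $\mathscr H_0$ is infinite, and $\mathbb C_{\mathscr H_0}$ is a full Γ-field with the countable closure property. Theorem A supplies the density hypothesis, so $\mathbb C_{\mathscr H_0}$ is quasiminimal. This proves (1). ∎
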